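\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\m{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Knotting of surfaces with bounded Willmore functional]
{Knotting of surfaces with bounded Willmore functional and arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bound on the Willmore functional of a closed surface embedded in $\R^3$
does not bound the genus. We prove that it still bounds the knotting of the
surface. For every $\Lambda$, only finitely many knots can be tied in surfaces
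with $W\leq\Lambda$, however many handles are added. Moreover, the double
$D\Omega$ of either side of such a surface has simplicial volume
$$\|D\Omega\|\leq C(\Lambda).$$
The main tool is a flux inequality for homotopically essential chords, in
which the mean curvature is the only curvature that appears.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma\subset\R^3$ be a smooth closed connected embedded surface, with
area measure $\mu$, second fundamental form $A$ and mean curvature vector
$H=\operatorname{tr}A$. Its Willmore functional is
$$W(\Sigma)=\frac14\int_\Sigma|H|^2d\mu .$$
It is invariant under M\"obius transformations of $S^3=\R^3\cup\{\infty\}$.
The infimum of $W$ is attained in every genus \cite{S,B-K}. The minimizer is
the Clifford torus in genus one (\cite{M-N}, and \cite{N-W} in higher
codimension), and a Lawson surface in large genus \cite{H-H}.

We would like to know how much of the topology of an embedding is controlled
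by the condition $W(\Sigma)\leq\Lambda$. When the genus is fixed, this
condition bounds $\int|A|^2d\mu$, and sequences of such surfaces have a
bubble tree description \cite{K-L,C-L}. In particular, Y.~Li \cite{L} showed
that such a sequence splits into finitely many pieces which converge after
rescaling, and that the limits together carry all of the total Gauss
curvature.

However, $W$ does not control the genus: the Lawson surfaces $\xi_{g,1}$ have
$W<8\pi$ for every $g$ \cite{K}. Without a genus bound there is no estimate of
$\int|A|^2d\mu$, the number of bubbles is unbounded, and blowup limits are only
varifolds. One may then suspect that many handles, suitably placed, make a
complicated knot cheap.

The classical lower bounds do not exclude this. For knotted tori they come from
the total absolute curvature and the bridge index \cite{L-R,K-M2}. But Kuiper
and Meeks \cite{K-M1} found knotted surfaces of every genus $g\geq3$ whose
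total absolute curvature is the least possible one. Finiteness theorems for
isotopy classes are known for stronger energies, which force uniform
$C^{1,\alpha}$ regularity and hence bound the genus \cite{K-S-M}. For complete
surfaces with finite $W$, the number of ends was studied in \cite{Z}.

In this paper we show that handles cannot make infinitely many knots cheap. We
work in the complement of $\Sigma$, where most of the handles can be ignored.

\begin{defi}\label{wall}
A side of $\Sigma$ is a component $\Omega$ of $S^3\setminus\Sigma$. Let
$\tilde\Omega$ be the universal cover of the compact manifold
$\overline\Omega$, and let $G$ be its deck group. A wall is a component of
$\partial\tilde\Omega$. A path in $\overline\Omega$ with endpoints on $\Sigma$
is essential if its lifts join different walls.
\end{defi}

For example, a handlebody has only one wall, whatever its genus. After a
M\"obius transformation we may assume that the side under consideration is
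bounded in $\R^3$, and we always do so. We write $\nu$ for the unit normal of
$\Sigma$ pointing into $\Omega$.

Our basic tool says that, where $H$ is small, two different walls can face each
other only if they are nearly parallel.

\begin{thm}\label{flux}
Let $\mathcal V$ be the set of pairs $(y,y')\in\Sigma\times\Sigma$ such that
the open segment $(y,y')$ lies in $\Omega$ and $[y,y']$ is essential. Let
$\chi\in C^1_c(\R^3)$ be a nonnegative and nonincreasing function of $|x|$. Then
\begin{multline}\label{fluxineq}
\iint_{\mathcal V}\min\{\chi(y),\chi(y')\}^2\,e^{-|y-y'|}\,|\nu(y)+\nu(y')|^2\,
\frac{|\nu(y')\cdot(y-y')|}{|y-y'|^3}\,d\mu(y')\,d\mu(y)\\
\leq32\pi\int_\Sigma|\nabla\chi|^2d\mu+8\pi\int_\Sigma\chi^2|H|\,d\mu .
\end{multline}
\end{thm}

From this we deduce that three walls can come together only at a bounded number
of places and scales. To state the result, recall that a compact polyhedron is
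\emph{simple} if it is locally homeomorphic to a plane, to three half-planes
with a common edge, or to the cone over the edges of a tetrahedron \cite{Mv}.
The points which are not of the first kind form its singular set. The cone
points are its vertices.

\begin{thm}\label{spine}
For every $\Lambda$ there is an $N=N(\Lambda)$ with the following property. If
$W(\Sigma)\leq\Lambda$, then each side $\Omega$ of $\Sigma$ contains a simple
polyhedron $X$, possibly empty, such that
\begin{itemize}
\item[{\rm 1)}] the singular set of $X$ has at most $N$ vertices and at most
$N$ components;
\item[{\rm 2)}] if $\tilde X\subset\tilde\Omega$ is the preimage of $X$, there
is a locally constant $G$-equivariant map $\ell$ from
$\tilde\Omega\setminus\tilde X$ to the set of walls, which equals $w$ on each
wall $w$.
\end{itemize}
\end{thm}

A compact oriented 3-manifold $M$ \emph{dominates} another one $E$ if there is
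a map $(M,\partial M)\rightarrow(E,\partial E)$ of nonzero degree. For a knot
$K\subset S^3$, let $E(K)$ be its exterior.

\begin{defi}
We say that $K$ is tied in $\Sigma$ if the closure of a side of $\Sigma$
dominates $E(K)$.
\end{defi}

If $\Sigma$ is isotopic to the connected sum of a tube around $K$ with any
closed surface, then $K$ is tied in $\Sigma$. Indeed, one side is a boundary
connected sum of $E(K)$ with another manifold, and collapsing the latter to a
point gives a map of degree one. In particular, this applies to a knotted tube
with any number of trivial handles.

Let $D\Omega$ be the double of $\overline\Omega$, and let $\|\cdot\|$ denote the
simplicial volume. Up to a universal factor, $\|D\Omega\|$ is the total volume
of the hyperbolic pieces of $D\Omega$. Theorem \ref{spine} leads to our main
result.

\begin{thm}\label{main}
For every $\Lambda$ there are a constant $C(\Lambda)$ and a finite set
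$\mathcal K(\Lambda)$ of knot types with the following property. Let $\Sigma$ be
a closed connected surface of any genus, embedded in $\R^3$, with
$W(\Sigma)\leq\Lambda$. Then
\begin{itemize}
\item[{\rm 1)}] $\|D\Omega\|\leq C(\Lambda)$ for each side $\Omega$ of $\Sigma$;
\item[{\rm 2)}] every knot tied in $\Sigma$ belongs to $\mathcal K(\Lambda)$.
\end{itemize}
\end{thm}

\begin{rem}
The surfaces themselves fall into infinitely many isotopy classes, even up to
adding trivial handles (see Section 7). Our proof uses compactness, and gives no
explicit value of $N(\Lambda)$ or $C(\Lambda)$.
\end{rem}

\begin{rem}
Theorem \ref{flux} is a local and integral counterpart of the argument of
Frankel \cite{F}, which also underlies Lawson's unknottedness theorem for
minimal surfaces \cite{La}. Its proof uses the flux of a graph as in
Jenkins--Serrin \cite{J-S}, and the comparison of two graphs as in Collin--Krust
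\cite{C-K}. The new point is that the flux, summed over all essential chords,
jumps with a favourable sign at every fold. The use of the boundary components
of $\tilde\Omega$ as vertices is related to the ideal simplicial volume of
\cite{F-M}. Bounds on the simplicial volume by the number of vertices of a
simple polyhedron appear in \cite{C-T}.
\end{rem}

\section{Preliminary}

From now on $\Lambda\geq4\pi$ is fixed. We write $B_r(x)$ for an open ball,
$B_r=B_r(0)$, and $|E|$ for the volume of $E\subset\R^3$. The letter $C$ denotes
absolute constants, unless a dependence is shown.

\subsection{Area bounds}
Assume $W(\Sigma)\leq\Lambda$. Simon's monotonicity formula \cite[Section 1]{S}
gives
\begin{equation}\label{upper}
\mu(B_r(x))\leq C\Lambda r^2\qquad\mbox{for all }x\in\R^3,\ r>0,
\end{equation}
and, for $y\in\Sigma$,
$$\pi\leq C\Big(r^{-2}\mu(B_r(y))+\int_{B_r(y)}|H|^2d\mu\Big).$$
It follows that
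\begin{equation}\label{lower}
\mu(B_r(y))\geq c(\Lambda)r^2>0\qquad\mbox{for }y\in\Sigma,\ 0<r\leq\diam\Sigma.
\end{equation}
Indeed, since $\Sigma$ is connected, $B_r(y)$ contains $n$ disjoint balls of
radius $r/4n$ centred on $\Sigma$. On one of them $\int|H|^2d\mu\leq4\Lambda/n$,
and we take $n=n(\Lambda)$ large.

For $L\geq10$, let $\chi_L$ be a smooth logarithmic cut-off function which is
radially nonincreasing, equals $1$ on $B_2$, vanishes outside $B_L$, and
satisfies $|\nabla\chi_L|\leq C/(|x|\log L)$. Summing over dyadic annuli, we get
\begin{equation}\label{log}
\int|\nabla\chi_L|^2d\mu\leq\frac{C\Lambda}{\log L}
\end{equation}
for every measure which satisfies \eqref{upper}.

\subsection{Nearest walls}
Put $d(x)=\dist(x,\Sigma)$. Let $x$ be an interior point of $\tilde\Omega$. We
use the same letter for its image in $\Omega$. The segment from $x$ to a nearest
point of $\Sigma$ lifts to a path from $x$ to a wall, which we call a
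\emph{nearest wall} of $x$. Whenever we work in a given ball contained in
$\Omega$, we fix a lift of this ball and identify the two. We use the following
facts.

\begin{itemize}
\item[(N1)] If every point of a connected set has only one nearest wall, then
this wall is the same for all of its points. This is because limits of nearest
points are nearest points, and walls are open and closed in
$\partial\tilde\Omega$.
\item[(N2)] If $y$ is a nearest point of $x$, then $y$ is the only nearest point
of every point of the open segment $(x,y)$.
\item[(N3)] For some $t_0=t_0(\Sigma)>0$, each point with $d<t_0$ has only one
nearest point. The preimage of $\{d<t_0\}$ is a disjoint union of collars of the
walls, and in the collar of $w$ the nearest wall is $w$.
\end{itemize}

The next lemma is a form of the Heintze--Karcher estimate \cite{H-K}.

\begin{lem}\label{HK}
Let $E\subset\Omega$ be compact with $d\leq2\sigma$ on $E$, and let
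$Y\subset\Sigma$ be the set of all nearest points of points of $E$. Then
$$|E|\leq4\sigma\mu(Y)+4\sigma^3\int_Y|H|^2d\mu .$$
\end{lem}

\begin{proof}
The set $E$ is contained in the image of
$$\{(y,t)\in Y\times[0,2\sigma]:d(y+t\nu(y))=t\}$$
under $(y,t)\mapsto y+t\nu(y)$. If $k_1,k_2$ are the principal curvatures, the
Jacobian is $(1-tk_1)(1-tk_2)$, and both factors are nonnegative on this set.
Hence it is at most $(1+t|H|/2)^2\leq2+2\sigma^2|H|^2$.
\end{proof}

\subsection{Results from topology}
We need the following two theorems in Section 6.

\begin{thm}[\cite{G}, see also \cite{B6}]\label{gromov}
{\rm 1)} A map between connected countable CW complexes which is an isomorphism
on $\pi_1$ preserves the $\ell^1$-seminorm on real homology.

{\rm 2)} If a closed oriented 3-manifold is obtained by gluing compact manifolds
along their boundary tori, then its simplicial volume is at most the sum of
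their relative simplicial volumes.

{\rm 3)} A circle bundle over a compact surface has relative simplicial volume
zero.
\end{thm}

\begin{thm}[\cite{B-R-W}]\label{BRW}
A compact orientable 3-manifold dominates the exteriors of only finitely many
knots in $S^3$.
\end{thm}

Here it does not matter whether one counts knots or exteriors, since a knot is
determined by its exterior up to mirror image \cite{G-L}.

\section{Proof of Theorem \ref{flux}}

By Mather's theorem \cite{Ma}, for almost every $a\in S^2$ the projection of
$\Sigma$ to $a^\perp$ is a stable map. Its set of critical values $\Gamma$ is then
a finite union of curves, which are smooth apart from finitely many cusps and
crossings. Over every other point of $\Gamma$ there is exactly one critical
point, and it is a fold. We fix such an $a$, and take coordinates
$(\xi,x_3)\in\R^2\times\R$ with $a=e_3$.

For $\xi\notin\Gamma$, the vertical line over $\xi$ meets $\overline\Omega$ in a
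bounded number of segments $c=[b,t]$, which we call chords. Locally
$b=(\xi,u(\xi))$ and $t=(\xi,v(\xi))$, with smooth functions $u<v$. Put
$$q_b=\sqrt{1+|\nabla u|^2},\qquad q_t=\sqrt{1+|\nabla v|^2},$$
so that $q_b\nu(b)=(-\nabla u,1)$ and $q_t\nu(t)=(\nabla v,-1)$. We define
$$\tau=|\nu(b)+\nu(t)|,\qquad J=\frac{\nabla v}{q_t}-\frac{\nabla u}{q_b}.$$
Thus $J$ is the horizontal part of $\nu(b)+\nu(t)$, and
\begin{equation}\label{J1}
|J|\leq\tau,\qquad|\dv J|\leq|H(b)|+|H(t)|.
\end{equation}
Since $q_b\nu(b)+q_t\nu(t)=(\nabla(v-u),0)$, we also have
\begin{equation}\label{J2}
J\cdot\nabla(v-u)=(q_b+q_t)\big(1+\nu(b)\cdot\nu(t)\big)=\tfrac12(q_b+q_t)\tau^2 .
\end{equation}

For any segment $c=[b,t]\subset\overline\Omega$ with endpoints on $\Sigma$, we set
$$\Phi(c)=\begin{cases}\min\{\chi(b),\chi(t)\}^2e^{-|b-t|}&\mbox{if $c$ is essential},\\
0&\mbox{otherwise}.\end{cases}$$
Being essential is preserved when $c$ moves continuously. The minimum of $\chi$
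on a segment is attained at an endpoint. Therefore
\begin{equation}\label{mono}
\Phi(c')\geq\Phi(c)\qquad\mbox{if $c'\subset c$ and $c'$ is essential.}
\end{equation}
Consider the bounded and compactly supported vector field
$$F(\xi)=\sum_{c\ {\rm over}\ \xi}\Phi(c)J(c),\qquad\xi\in\R^2\setminus\Gamma .$$

\noindent{\it Step 1: The divergence of $F$ away from $\Gamma$.}
The field $F$ is locally Lipschitz on $\R^2\setminus\Gamma$. For an essential
chord let $\zeta=\min\{\chi(b),\chi(t)\}$. As a function of $\xi$, it satisfies
$|\nabla\zeta|\leq q_b|\nabla\chi(b)|+q_t|\nabla\chi(t)|$. By \eqref{J1},
\eqref{J2} and Young's inequality,
\begin{align}
\dv(\Phi J)&=\Phi\dv J-\Phi\,J\cdot\nabla(v-u)+2\zeta e^{-(v-u)}\nabla\zeta\cdot J\notag\\
&\leq\sum_{y\in\{b,t\}}q_y\Big(\chi(y)^2|H(y)|+4|\nabla\chi(y)|^2-\tfrac14\Phi\tau^2\Big).
\label{div}
\end{align}
Since $q_y\,d\xi=d\mu(y)$, the first line also shows that $\dv F$ is integrable
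on $\R^2\setminus\Gamma$.

\medskip
\noindent{\it Step 2: The jump of $F$ along $\Gamma$.}
Consider a smooth point of $\Gamma$, and let $y$ be the fold over it. Let $n$ be
the unit normal of $\Gamma$ pointing to the side covered by the two sheets which
meet at $y$. The field $F$ has continuous limits $F_+$ from this side and $F_-$
from the other side. We claim that
\begin{equation}\label{jump}
(F_+-F_-)\cdot n\leq0 .
\end{equation}
The chords which stay away from $y$ do not contribute. There are two cases.

Case 1: the thin region between the two sheets lies in $\Omega$. Then there is one
additional chord on the positive side. It shrinks to the point $y$, so it is not
essential, and $F_+=F_-$.

Case 2: this region lies outside $\Omega$. Then $\nu(y)=-n$, and a chord
$c=[b,t]$ on the negative side splits into $c'=[b,y]$ and $c''=[y,t]$. With
$\alpha=\nu(b)\cdot n$ and $\beta=\nu(t)\cdot n$, we have
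$$(F_+-F_-)\cdot n=\Phi(c')(\alpha-1)+\Phi(c'')(\beta-1)-\Phi(c)(\alpha+\beta).$$
If $c$ is not essential, this is clearly nonpositive. If $c$ is essential, then
so is at least one of $c'$ and $c''$, say $c'$. The right-hand side equals
$$-\big(\Phi(c')-\Phi(c)\big)(1-\alpha)-\Phi(c'')(1-\beta)-\Phi(c)(1+\beta),$$
which is nonpositive by \eqref{mono}. This proves \eqref{jump}.

\medskip
\noindent{\it Step 3: Integration.}
We apply the divergence theorem on each component of $\R^2\setminus\Gamma$. Since
$F$ is bounded, the cusps and crossings give no contribution, and we get
$$\int_{\R^2\setminus\Gamma}\dv F\,d\xi=-\int_\Gamma(F_+-F_-)\cdot n\,ds\geq0 .$$
Almost every $y\in\Sigma$ is an endpoint of exactly one chord $c_a(y)$ parallel to
$a$. Hence \eqref{div} gives
\begin{equation}\label{onedir}
\int_\Sigma(\Phi\tau^2)(c_a(y))\,d\mu(y)\leq16\int_\Sigma|\nabla\chi|^2d\mu
+4\int_\Sigma\chi^2|H|\,d\mu .
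\end{equation}
Now we integrate over $a\in S^2$. For fixed $y$, the map
$y'\mapsto(y'-y)/|y'-y|$ is injective on $\{y':(y,y')\in\mathcal V\}$, and its
Jacobian is $|\nu(y')\cdot(y-y')|/|y-y'|^3$. The directions $a$ and $-a$ give the
same chord. So the integral of the left-hand side of \eqref{onedir} is twice the
left-hand side of \eqref{fluxineq}, and the theorem follows. \qed

\section{Analysis of the inscribed balls}

In this section we show that a ball inscribed in $\Omega$, around which $H$ is
small in $L^1$, is surrounded essentially by at most two walls. Since $|H|^2\mu$
may still concentrate, there can be tiny knots near the ball which bring in
further walls. We get rid of them by a majority rule.

Let $\Sigma_k$ be a sequence of surfaces with bounded sides $\Omega_k$. We write
$\mu_k$, $H_k$ and $d_k$ for the corresponding objects.

\begin{defi}
The sequence is almost minimal if $W(\Sigma_k)\leq\Lambda$ and
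$$\int_{B_R}|H_k|\,d\mu_k\rightarrow0\qquad\mbox{for every }R.$$
It is flat if, in addition, $d_k(0)\rightarrow0$ and
$B_{R_k}(R_ke_3)\subset\Omega_k$ for some $R_k\rightarrow+\infty$.

If the sequence is almost minimal and $B_1\subset\Omega_k$ for all $k$, we call
$p\in\partial B_1$ a contact point when $d_k(p)\rightarrow0$.
\end{defi}

For $p\in\partial B_1$ and $0<\sigma\leq\frac14$, we set
$$Z(p,\sigma)=B_{\sigma/2}((1-\sigma)p)\subset B_1,$$
and denote by $\Pi_p$ the orthogonal projection to the tangent plane of
$\partial B_1$ at $p$.

\begin{defi}
A wall $w$ prevails in a ball $Z\subset\Omega$ if $w$ is the only nearest wall of
all points of $Z$ outside a set of volume at most $|Z|/1000$.
\end{defi}

\subsection{Flatness near a contact point}

\begin{lem}\label{flat}
For a flat sequence, the nearest points of $z=(\xi,z_3)$ converge to $(\xi,0)$,
uniformly for $z$ in compact subsets of $\{z_3>0\}$.
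\end{lem}

\begin{proof}
It suffices to prove this along a subsequence. By \eqref{upper}, we may assume
that $\Sigma_k$ converges to a varifold $V$, whose weight $\|V\|$ satisfies
\eqref{upper}. It is stationary, and is supported in $\{x_3\leq0\}$. Since
$\diam\Sigma_k\rightarrow+\infty$, \eqref{lower} shows that $0$ lies in its
support.

Near this support we may use the test field $\chi_L^2e_3/(1-x_3)$. Writing
$\nabla^S$ for the gradient along a plane $S$, we get by the Cauchy--Schwarz
inequality and \eqref{log}
$$\int\frac{\chi_L^2|\nabla^Sx_3|^2}{(1-x_3)^2}\,dV(x,S)\leq
4\int|\nabla\chi_L|^2d\|V\|\leq\frac{C\Lambda}{\log L}.$$
Letting $L\rightarrow+\infty$, we see that $S$ is horizontal $V$-almost
everywhere. Stationarity now says that $\int\partial_i\varphi\,d\|V\|=0$ for
$i=1,2$ and all $\varphi\in C^1_c(\R^3)$. So $\|V\|$ is invariant under horizontal
translations, and its support contains the plane $\{x_3=0\}$. Every point of this
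plane is therefore a limit of points of $\Sigma_k$.

Let $z_k\rightarrow z$ with $z_3>0$. A limit $y$ of nearest points of $z_k$
satisfies $y_3\leq0$ and $|y-z|\leq z_3$. Hence $y=(\xi,0)$.
\end{proof}

\begin{cor}\label{flat2}
For each $\delta>0$ there is a $\sigma_1=\sigma_1(\delta,\Lambda)>0$ with the
following property. If $p$ is a contact point and $\sigma\leq\sigma_1$, then for
all large $k$, every nearest point $y$ of every $z\in Z(p,\sigma)$ satisfies
$$|y-\Pi_p(z)|\leq\delta\sigma .$$
\end{cor}

\begin{proof}
Otherwise there are $\sigma_j\rightarrow0$, and for each $j$ a sequence with a
contact point $p_j$, such that the conclusion fails for $\sigma_j$ and infinitely
many $k$. From the $j$-th sequence we choose such a surface with
$$d(p_j)\leq\sigma_j/j,\qquad\int_{B_2}|H|\,d\mu\leq\sigma_j/j .$$
We apply to it a similarity of ratio $1/\sigma_j$ which sends $p_j$ to $0$ and $0$
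to $e_3/\sigma_j$. This gives a flat sequence, and $Z(p_j,\sigma_j)$ becomes
$B_{1/2}(e_3)$. This contradicts Lemma \ref{flat}.
\end{proof}

\subsection{Two contact points}
Theorem \ref{flux} is used only in the next lemma.

\begin{lem}\label{two}
Let $p$ and $p'$ be contact points with $p'\neq\pm p$. After passing to a
subsequence, the following holds for each sufficiently small $\sigma$ and all
large $k$: if $w$ prevails in $Z(p,\sigma)$ and $w'$ prevails in $Z(p',\sigma)$,
then $w=w'$.
\end{lem}

\begin{proof}
We may assume that $|H_k|^2\mu_k$ converges weakly to a finite measure $\m$. For
small $\sigma$, the closed annulus $\{\sigma/20\leq|y-p|\leq\sigma\}$ has
$\m$-measure less than $1/32$, and so does the same annulus around $p'$. Let
$\delta\leq1/20$ be small, and let $\sigma\leq\sigma_1(\delta,\Lambda)$. Suppose
that for infinitely many $k$ there are walls $w\neq w'$ as in the statement. We
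consider only such $k$, and take them large.

We first find many nearest points on each of the two walls. The ball $Z(p,\sigma)$
has volume $\pi\sigma^3/6$, and its part where $|\Pi_p(z)-p|<\sigma/10$ has volume
at most $\pi\sigma^3/100$. So there is a compact set $E\subset Z(p,\sigma)$ with
$|E|\geq\sigma^3/4$, on which $|\Pi_p(z)-p|\geq\sigma/10$ and $w$ is the only
nearest wall. Let $Y$ be the set of its nearest points. By Corollary \ref{flat2},
$d_k\leq2\sigma$ on $E$, and $Y$ lies in the annulus above. Lemma \ref{HK} gives
$$\mu_k(Y)\geq\sigma^2/32 .$$
In the same way we get $E'\subset Z(p',\sigma)$ and $Y'$, with
$\mu_k(Y')\geq\sigma^2/32$.

Next we show that $Y\times Y'\subset\mathcal V$. Let $y\in Y$ be a nearest point of
$z\in E$, and let $y'\in Y'$. By Corollary \ref{flat2},
$$|y-p|\leq\sigma,\qquad|y|\leq1+\delta\sigma+\sigma^2,\qquad|\nu(y)+p|\leq4\delta,$$
and similarly for $y'$. Put $\gamma=|p-p'|/2$ and $e=(y'-y)/|y'-y|$. If $\delta$
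and $\sigma$ are small in terms of $p$ and $p'$, then
\begin{equation}\label{angles}
\min\{e\cdot\nu(y),\,-e\cdot y,\,-e\cdot\nu(y'),\,e\cdot y'\}\geq\frac\gamma2,\qquad
|\nu(y)+\nu(y')|\geq\frac{|p+p'|}{2}.
\end{equation}
The ball $B=B_{d_k(z)}(z)\subset\Omega_k$ has radius at least $\sigma/2$. Hence it
contains $y+se$ for $0<s\leq s_0=\sigma\gamma/4$. Moreover,
$$|y+s_0e|^2\leq1+\sigma\big(3\delta+4\sigma-\gamma^2/4\big)<1$$
when $\delta,\sigma\leq\gamma^2/100$. The same holds at the other end. So the
segment $(y,y')$ starts in $B$, enters $B_1$ before it leaves $B$, and ends in the
corresponding ball at $y'$. In particular it lies in $\Omega_k$. The convex set
$B\cap B_1$ contains both $z$ and $y+s_0e$. Therefore the lift of $[y,y']$ which
passes through the chosen lift of $B_1$ starts on $w$. Likewise it ends on $w'$.
Thus $(y,y')\in\mathcal V$.

We now apply Theorem \ref{flux} with $\chi=\chi_L$. By \eqref{angles} and
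\eqref{log},
$$c(p,p')\,\sigma^4\leq\frac{C\Lambda}{\log L}+8\pi\int_{B_L}|H_k|\,d\mu_k,$$
where $c(p,p')>0$. Letting $k\rightarrow+\infty$ and then $L\rightarrow+\infty$, we
get a contradiction.
\end{proof}

\subsection{Balls without concentration}

\begin{defi}
A point $x\in\Omega$ is sharp if it has nearest points $y$ and $y'$ with
$(y-x)\cdot(y'-x)\geq0$ which give different nearest walls.
\end{defi}

\begin{lem}\label{clean}
There is an $\epsilon=\epsilon(\Lambda)\in(0,\frac12]$ such that, if
$W(\Sigma)\leq\Lambda$, no sharp point $x$ satisfies
\begin{equation}\label{small}
\int_{B_{d(x)/\epsilon}(x)}|H|^2d\mu\leq\epsilon .
\end{equation}
\end{lem}

\begin{proof}
Suppose that $x$ is sharp and satisfies \eqref{small}. If $B_{d(x)}(x)$ contains a
sharp point $x_1$ with $d(x_1)\leq d(x)/2$, then $x_1$ also satisfies
\eqref{small}, because $B_{d(x_1)/\epsilon}(x_1)\subset B_{d(x)/\epsilon}(x)$. In
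this case we replace $x$ by $x_1$. By (N3), this process stops.

Assume the lemma is false. Taking $\epsilon_k\rightarrow0$ and rescaling, we get a
sequence for which $0$ is a sharp point, $d_k(0)=1$, and $B_1$ contains no sharp
point with $d_k\leq\frac12$. It is almost minimal by \eqref{upper} and
\eqref{small}. Let $y_k$ and $y_k'$ be nearest points of $0$ as in the definition,
and let $w_k\neq w_k'$ be their walls. We may assume that $y_k\rightarrow p$ and
$y_k'\rightarrow p'$. These are contact points with $p\cdot p'\geq0$.

Fix a small $\sigma$, and let $k$ be large. By Corollary \ref{flat2}, each
$z\in Z(p,\sigma)$ has $d_k(z)\leq\frac12$, and sees any two of its nearest points
under an acute angle. Since $z$ is not sharp, it has only one nearest wall. The
ball $Z(p,\sigma)$ contains $(1-\sigma)y_k$, so by (N1) and (N2) this wall is
$w_k$. Similarly, $w_k'$ is the only nearest wall throughout $Z(p',\sigma)$. This
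is absurd if $p=p'$, and contradicts Lemma \ref{two} if $p\neq p'$.
\end{proof}

\subsection{Balls with concentration}

\begin{lem}\label{prevail}
There is a $\sigma_0=\sigma_0(\Lambda)\in(0,\frac14]$ with the following property.
If $p$ is a contact point and $j\geq0$ is an integer, then for all large $k$ there
is a wall which prevails in each of the balls $Z(p,2^{-i}\sigma_0)$,
$0\leq i\leq j$.
\end{lem}

\begin{proof}
We first show that, for a flat sequence, some wall prevails in $Z=B_{1/2}(e_3)$ for
all large $k$. It suffices to prove this along a subsequence. So we assume
$|H_k|^2\mu_k\rightharpoonup\m$. Let $\epsilon$ be as in Lemma \ref{clean}. Only
finitely many points of the plane $\{x_3=0\}$ are atoms of $\m$ of mass at least
$\epsilon$. Removing small discs around them from a large disc, we get a compact
connected set $U\subset\R^2$ without such atoms, and a compact set $Z'\subset Z$
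lying over the interior of $U$, with $|Z\setminus Z'|\leq|Z|/1000$.

By the compactness of $U$, there is a $\rho\in(0,\frac14)$ such that for large $k$
$$\int_{B_{5\rho/\epsilon}((\xi,0))}|H_k|^2d\mu_k\leq\epsilon\qquad\mbox{for all }\xi\in U.$$
Let $T=U\times[\rho/2,2\rho]$. By Lemma \ref{flat}, for large $k$ each $z\in T$ has
$d_k(z)\leq3\rho$, and sees any two of its nearest points under an acute angle. By
Lemma \ref{clean}, $z$ is not sharp. So by (N1), one wall $w_k$ is the only nearest
wall throughout $T$.

Now let $y$ be any nearest point of a point of $Z'$. By Lemma \ref{flat},
$y+\rho\nu(y)\in T$ when $k$ is large. By (N2), the wall given by $y$ is $w_k$.
Hence $w_k$ prevails in $Z$.

The argument of Corollary \ref{flat2} now gives a $\sigma_0(\Lambda)$ such that, for
any contact point $p$ and any $\sigma\leq\sigma_0$, some wall prevails in
$Z(p,\sigma)$ for all large $k$. The intersection $Z(p,\sigma)\cap Z(p,\sigma/2)$
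contains a ball of radius $\sigma/8$, whose volume is $|Z(p,\sigma)|/64$. So the
walls prevailing in these two balls coincide.
\end{proof}

Let $W(\Sigma)\leq\Lambda$. For each $x\in\Omega$ we choose a nearest point $y(x)$,
and set
$$Z_x=B_{\sigma_0d(x)/2}\big(y(x)+\sigma_0(x-y(x))\big)\subset B_{d(x)}(x).$$
A lift of $x$ determines a lift of $B_{d(x)}(x)$, and hence of $Z_x$. We define the
\emph{label} of this lift of $x$ to be a wall which is the only nearest wall on a
subset of $Z_x$ of the largest volume. As $G$ acts freely, we can break ties so that
the labels are $G$-equivariant.

\begin{pro}\label{labels}
There is a $\kappa=\kappa(\Lambda)\in(0,\frac1{10})$ with the following property. If
$W(\Sigma)\leq\Lambda$, $x\in\Omega$, and
\begin{equation}\label{good}
\int_{B_{d(x)/\kappa}(x)}|H|\,d\mu\leq\kappa\,d(x),
\end{equation}
then at most two labels occur in each lift of $B_{\kappa d(x)}(x)$.
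\end{pro}

\begin{proof}
If not, after rescaling we get an almost minimal sequence with $B_1\subset\Omega_k$
and $d_k(0)=1$, and points $x_k^1,x_k^2,x_k^3\rightarrow0$ with three different labels
$w_k^1,w_k^2,w_k^3$. We may assume that $y(x_k^i)\rightarrow p_i$. Then each $p_i$ is a
contact point, and the balls $Z_{x_k^i}$ converge to $Z(p_i,\sigma_0)$. For large $k$,
the wall which prevails in $Z(p_i,\sigma_0)$ is the only nearest wall on more than half
of $Z_{x_k^i}$, so it is $w_k^i$. By Lemma \ref{prevail}, for each $j$ and all large
$k$, the wall $w_k^i$ prevails in $Z(p_i,2^{-j}\sigma_0)$.

In particular, the points $p_i$ are distinct. Among three points of a sphere, two are
not antipodal. Lemma \ref{two}, applied to these two points, gives a contradiction.
\end{proof}

\section{Proof of Theorem \ref{spine}}

Let $\kappa$ be as in Proposition \ref{labels}. We decompose $\Omega$ into the maximal
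dyadic cubes $Q\subset\Omega$ with $\diam Q\leq\kappa\dist(Q,\Sigma)$. If $x_Q$ is the
centre of $Q$, then
\begin{equation}\label{whitney}
\tfrac14\kappa\,d(x_Q)\leq\diam Q\leq\kappa\,d(x_Q).
\end{equation}
We call $Q$ \emph{bad} if $x_Q$ does not satisfy \eqref{good}.

\begin{lem}\label{count}
The number of bad cubes is at most $C(\kappa)\Lambda^4$.
\end{lem}

\begin{proof}
Put
$$R_Q=d(x_Q)/\kappa,\qquad B_Q=B_{R_Q}(x_Q),\qquad a_Q=R_Q^{-1}\int_{B_Q}|H|\,d\mu .$$
A cube is bad exactly when $a_Q>\kappa^2$. For $y\in\Sigma$ and $j\in\Z$, we set
$$b_j=2^{-j}\int_{B_{2^j}(y)}|H|\,d\mu,\qquad
h_j=\Big(\int_{B_{2^j}(y)\setminus B_{2^{j-1}}(y)}|H|^2d\mu\Big)^{1/2}.$$
By \eqref{upper}, $b_j\leq C\Lambda^{1/2}\sum_{i\leq j}2^{i-j}h_i$. Young's inequality
for convolutions gives
$$\sum_jb_j^2\leq C\Lambda\sum_jh_j^2\leq C\Lambda^2 .$$
The cubes have disjoint interiors. So by \eqref{whitney}, at most $C(\kappa)$ of them
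satisfy both $y\in B_Q$ and $2^{j-2}<R_Q\leq2^{j-1}$. For these cubes $a_Q\leq4b_j$.
Hence
$$\sum_{Q:\,y\in B_Q}a_Q^2\leq C(\kappa)\Lambda^2\qquad\mbox{for all }y\in\Sigma .$$
By \eqref{upper} again, $a_Q^2\leq C\Lambda\int_{B_Q}|H|^2d\mu$. Therefore
$$\sum_Qa_Q^4\leq C\Lambda\int_\Sigma|H(y)|^2\sum_{Q:\,y\in B_Q}a_Q^2\,d\mu(y)
\leq C(\kappa)\Lambda^4,$$
and the lemma follows.
\end{proof}

\noindent{\it Proof of Theorem \ref{spine}.}
Cubes which touch have comparable sizes. By coning from the centres of the minimal
square faces, and then from the centres of the cubes, we get a locally finite
triangulation of $\Omega$ with at most $C$ tetrahedra in each cube. We lift it to
$\tilde\Omega$, and give each vertex its label.

By Proposition \ref{labels}, a tetrahedron whose vertices carry three or four
different labels lies over a bad cube. By Lemma \ref{count}, there are at most
$N=N(\Lambda)$ such tetrahedra modulo $G$. All but finitely many cubes lie in
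$\{d<t_0/2\}$. By (N3), a tetrahedron over such a cube lies in the collar of a wall
$w$, and all of its vertices have the label $w$.

For each wall $w$, let $\lambda_w$ be the function which is affine on each
tetrahedron, equals $1$ at the vertices with label $w$, and equals $0$ at the other
vertices. Let $\tilde X$ be the set where $\max_w\lambda_w$ is attained by at least
two walls. It is $G$-invariant, and its image $X$ is a compact subset of $\Omega$.
Outside $\tilde X$, let $\ell$ be the wall which attains the maximum. Since $\ell=w$
near $w$, this map extends to the walls, and 2) holds.

In a tetrahedron with one, two, three or four labels, $\tilde X$ is respectively
empty, a triangle or a quadrilateral, three discs with a common edge, or the cone over
the edges of a tetrahedron. In a triangular face it is empty, an arc or a tripod. It
meets an edge with two labels at the midpoint, and each adjacent tetrahedron contains
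exactly one corner of a disc there, so that these corners close up to a disc. Thus $X$
is a simple polyhedron. Its singular set meets only the tetrahedra with at least three
labels, and in each of them it is connected and has at most one vertex. This proves
1). \qed

\section{Proof of Theorem \ref{main}}

Let $X$ and $\ell$ be as in Theorem \ref{spine}. Let $M\subset\Omega$ be a regular
neighbourhood of $X$, and let $R$ be the closure of $\overline\Omega\setminus M$. Thus
$\partial R=\Sigma\cup\partial M$. We begin with two observations.

First, $M=M_0\cup M_1$, where $M_0$ is a regular neighbourhood of the singular set of
$X$, and $M_1$ is an $I$-bundle over the compact surface $S=X\cap M_1$. They meet along
the annuli lying over $\partial S$. The manifold $M_0$, together with these annuli, is
glued from at most $N$ standard blocks around the vertices, and at most $N$ standard
solid tori around the singular circles (cf.\ \cite{Mv}). So it belongs to a finite list
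which depends only on $N$. We have no bound on the genus of $S$.

Second, since $\Sigma$ is connected, $G$ acts transitively on the walls. The stabilizer
of a wall is, up to conjugation, the image $P$ of $\pi_1(\Sigma)$ in $G$. Let
$\hat\Omega\rightarrow\overline\Omega$ be the covering which corresponds to $P$. Its
points are the $G$-orbits of pairs $(x,w)$, where $x\in\tilde\Omega$ and $w$ is a wall.
Hence $x\mapsto(x,\ell(x))$ defines a continuous section
$$s:R\rightarrow\hat\Omega,$$
whose restriction to $\Sigma$ is the lift which induces the surjection
$\pi_1(\Sigma)\rightarrow P$.

\medskip
\noindent{\it Proof of 1).}
Let $\mathcal Y$ be the space obtained by attaching the two ends of
$\hat\Omega\times[0,1]$ to two copies of $\overline\Omega$ by the covering map. We
regard $D\Omega$ as two copies of $\overline\Omega$ joined by $\Sigma\times[0,1]$, and
the double $DM$ as two copies of $M$ joined by $\partial M\times[0,1]$. The inclusions
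and the map $s\times\mathrm{id}$ define maps
$$i:D\Omega\rightarrow\mathcal Y,\qquad i':DM\rightarrow\mathcal Y .$$
By van Kampen's theorem, both $D\Omega$ and $\mathcal Y$ have fundamental group
$G*_PG$, and $i$ induces an isomorphism. The boundary of the chain
$s\times\mathrm{id}:R\times[0,1]\rightarrow\mathcal Y$ is the difference of the cycles
given by $i$ and $i'$. So by Theorem \ref{gromov},
$$\|D\Omega\|=\|i_*[D\Omega]\|=\|i'_*[DM]\|\leq\|DM\| .$$
The doubles of the annuli $M_0\cap M_1$ are tori, which cut $DM$ into two parts. The
part coming from $M_1$ is a circle bundle over $S$. The part coming from $M_0$ belongs
to a finite list depending only on $N$. By Theorem \ref{gromov} again,
$\|DM\|\leq C(\Lambda)$. \qed

\medskip
\noindent{\it Proof of 2).}
Let $K$ be a nontrivial knot, let $E=E(K)$, and let
$f:(\overline\Omega,\Sigma)\rightarrow(E,\partial E)$ have nonzero degree. Recall that
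$E$ is aspherical, and that $\pi_1(\partial E)=\Z^2$ injects into $\pi_1(E)$. So the
covering $\hat E$ which corresponds to this subgroup deformation retracts to a lift $T$
of $\partial E$. The map $f$ lifts to a map $\hat f:\hat\Omega\rightarrow\hat E$ with
$\hat f(s(\Sigma))\subset T$.

Applying the deformation retraction to $\hat f\circ s$, we get a homotopy of $f|_R$,
fixed on $\Sigma$, to a map into $\partial E$. We extend this homotopy to
$\overline\Omega$. Thus we may assume that $f(R)\subset\partial E$. Then the degree of
$f$ is the sum of its degrees on the components of $M$. So some component $M'$ of $M$
dominates $E$.

It remains to reduce the genus of $S\cap M'$. Suppose that this surface contains an
orientable subsurface $S'$ of genus two with one boundary curve. Since $M'$ is
orientable, the $I$-bundle over $S'$ is $S'\times[0,1]$. The restriction of $f$ to
$S'\times\{0\}$ induces a homomorphism
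$$\Z^4=H_1(S')\rightarrow\pi_1(\partial E)=\Z^2 .$$
Its kernel contains a primitive class, which is represented by a nonseparating simple
closed curve $\gamma\subset S'$. Then $f(\gamma\times\{0\})$ is null-homotopic in
$\partial E$. The curve $f(\gamma\times\{1\})$ is null-homotopic in $E$, and hence also
in $\partial E$. Since $\pi_2(E)=0$, the restriction of $f$ to $\gamma\times[0,1]$
extends to a map
$$\big(D^2\times[0,1],\,D^2\times\{0,1\}\big)\rightarrow(E,\partial E).$$
We cut $M'$ along $\gamma\times[0,1]$, glue in two copies of $D^2\times[0,1]$, and use
this map on both of them. The two copies have opposite orientations, so the degree does
not change. The new manifold is connected and oriented, it contains the same part of
$M_0$, and the base of its $I$-bundle has been compressed along $\gamma$.

After finitely many steps, each component of the base is orientable of genus at most
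one, or nonorientable of genus at most four. The total number of boundary curves of the
base is bounded in terms of $N$. If the base has a closed component, then by
connectedness the whole manifold is the $I$-bundle over it. Hence the manifold we obtain
belongs to a finite list which depends only on $N$, and it dominates $E(K)$. By Theorem
\ref{BRW}, there are only finitely many possibilities for $K$. \qed

\section{A remark about thin $I$-bundles}

The $I$-bundles of unbounded genus which we met above do occur. Take two parallel copies
of the Lawson surface $\xi_{g,1}$, $g\geq1$, at a very small distance $h$. At the scale
$h$ they are close to two parallel planes. We join them by a rescaled copy of a fixed
tube tied in a trefoil. This gives a surface of genus $2g$ whose Willmore functional is
bounded independently of $g$.

The side between the two copies is the union of
$(\xi_{g,1}\setminus\mbox{disc})\times[0,1]$ and the trefoil exterior along an essential
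annulus. Its boundary is incompressible. So these surfaces remain distinct after adding
trivial handles, and Theorem \ref{main} cannot be improved to a finiteness theorem for
stable isotopy classes.

Tubes around connected sums of figure-eight knots show that $C(\Lambda)$ must grow at
least linearly in $\Lambda$. We do not know its true order of growth.

\end{document}
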